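\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Sph{\mathbb S^2}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cW{\mathcal W}
\def\eps{\varepsilon}\def\Id{\mathrm{Id}}\def\HS{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Equipartition of elastic waves in polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the energy of an elastic wave is eventually shared between pressure and shear waves in a homogeneous isotropic solid with flat faces and sharp edges. The solid may be the regular tetrahedron or almost any polyhedron in $\R^3$, the Lam\'e parameters are arbitrary, and each face is clamped or traction-free. We prove that the high-frequency energy of the fundamental solution converges as $t\to\infty$, in mean square with respect to the pole, to the uniform distribution in position, direction and polarization, with shear and pressure energies in the ratio $2(c_p/c_s)^3$. This is Weaver's equipartition law, obtained here without randomness in the medium and without averaging in time. We also show that the elastic operator is quantum ergodic and quantum mixing, so that almost every normal mode obeys the same law.
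\end{abstract}

\maketitle

\section{Introduction}

This paper is about the long-time behavior of elastic waves in a solid with edges. A point impulse in an isotropic solid emits a pressure wave ($p$-wave) and a slower shear wave ($s$-wave), and the boundary converts part of each into the other \cite{Taylor}. Katsnelson \cite{Kat}, building on the scalar theory of Melrose, Vasy and Wunsch \cite{MVW,Vasy}, analyzed the first encounter of these waves with an edge and showed that the diffracted waves are weaker than the incident one. His result concerns short times and edge manifolds, which model a solid near an edge and away from its faces. Here we follow the fundamental solution in an actual polyhedral solid through arbitrarily many reflections and conversions, and ask where its energy ends up.

The expected answer is due to Weaver \cite{Weaver}. The field should become diffuse, that is, uniform in position and direction, with
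\begin{equation}\label{eq:weaver}
\frac{\text{shear energy}}{\text{pressure energy}}=2\Big(\frac{c_p}{c_s}\Big)^3
\end{equation}
in every part of the body, whatever the source. Here $c_p,c_s$ are the two wave speeds. The usual explanations invoke disorder in the medium or a curved boundary with chaotic rays. A homogeneous polyhedron has neither. We will show that mode conversion alone is enough.

\subsection{Basic setup}
A \emph{polyhedron} is a bounded connected Lipschitz domain $\Omega\subset\R^3$, not necessarily convex, whose boundary lies in a finite union of planes. Let $\Pi_1,\dots,\Pi_N$ be the minimal such family, so that $N\ge4$. Let $n_j$ be a unit normal to $\Pi_j$ and $R_j=I-2n_jn_j^T$. We write $\cE$ for the union of the lines $\Pi_i\cap\Pi_j$, and call the sets $(\partial\Omega\cap\Pi_j)\setminus\cE$ the faces.

\begin{definition}
The faces of $\Omega$ are \emph{independent} if $R_{j_1}\cdots R_{j_k}\ne I$ whenever $k\geq1$ and $j_i\neq j_{i+1}$ for all $i$.
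\end{definition}

This is a condition on the normals only. It holds for the regular tetrahedron and, for each $N$, for almost every $(n_1,\dots,n_N)$; see Lemma \ref{lem:group}.

Fix constants $\mu>0$ and $\lambda>-2\mu/3$, and declare each face to be clamped or traction-free. Let $L$ be the self-adjoint operator on $L^2(\Omega;\C^3)$ given by the form
$$\int_\Omega \lambda|\operatorname{div}u|^2+2\mu|\nabla_su|^2\,dx$$
on the $H^1$ fields vanishing on the clamped faces, where $\nabla_s$ is the symmetrized gradient. By Korn's inequality there is an orthonormal basis of normal modes, $L\phi_j=\omega_j^2\phi_j$ with $0\le\omega_j\to\infty$. The symbol of $L$ is $|\xi|^2(c_p^2\pi_p+c_s^2\pi_s)$, where
$$c_p=\sqrt{\lambda+2\mu}>c_s=\sqrt\mu,\qquad \pi_p(\xi)=\xi\xi^T/|\xi|^2,\qquad \pi_s=I-\pi_p .$$
We put $U(t)=e^{-it\sqrt L}$.

An \emph{observable} is a $3\times3$ classical pseudodifferential operator $A$ of order $0$ whose kernel is compactly supported in $\Omega\times\Omega$. It is \emph{diagonal} if its principal symbol $a$ commutes with $\pi_p$. For example, the symbol $\varphi(x)\pi_s(\xi)$ measures the shear energy weighted by $\varphi$. The value of $A$ in a diffuse field is
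\begin{equation}\label{eq:mean}
\langle a\rangle=\frac{1}{4\pi|\Omega|(c_p^{-3}+2c_s^{-3})}\int_{\Omega\times\Sph}\tr\big[(c_p^{-3}\pi_p+c_s^{-3}\pi_s)\,a\big]\,dx\,dv .
\end{equation}
Taking $a=\varphi\pi_s$ and $a=\varphi\pi_p$ gives the ratio \eqref{eq:weaver}.

Finally, for $f\in L^2(\R^3;\C^3)$, a pole $o\in\Omega$ and $h>0$, let
$$(\partial_t^2+L)u=0,\qquad u|_{t=0}=0,\qquad \partial_tu|_{t=0}=f_{o,h}:=h^{-3/2}f\big((\cdot-o)/h\big)\big|_\Omega .$$
Thus $u$ is the fundamental solution with its pole smeared at the scale $h$, and $f$ determines the radiation pattern. The energy of $u$ is carried by
$$w_{o,h}(t)=\partial_tu-i\sqrt Lu=U(t)f_{o,h},$$
whose squared norm is twice the sum of the kinetic and elastic energies.

\subsection{Past results}
Weaver \cite{Weaver} obtained \eqref{eq:weaver} by counting modes, assuming that they are equally excited. Ryzhik, Papanicolaou and Keller \cite{RPK} found the same ratio as the equilibrium of the radiative transfer equations of a random medium, and equipartition has been observed in the coda of earthquakes \cite{Hen}. Colin de Verdi\`ere \cite{CdV} discusses it as a mathematical problem.

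For the scalar Laplacian, ergodicity of the billiard flow implies equidistribution of almost all eigenfunctions \cite{GL,ZZ}. Among flat tables, ergodicity was proved for a residual set of polygons in \cite{KMS}. Recent preprints \cite{O1,O2} prove ergodicity and weak mixing for all triangles with an irrational angle. Convergence without a time average is a question of mixing, which to our knowledge is not known for the billiard in any polygon or polyhedron.

Elastic rays split at the boundary, so they do not form a flow \cite{SV}. Couchman, Ott and Antonsen \cite{COA} found numerically that splitting makes rays more chaotic. Jakobson, Safarov and Strohmaier \cite{JSS} proved a quantum ergodicity theorem for ray-splitting systems under an ergodicity hypothesis, with examples for discontinuous metrics given in an appendix by Colin de Verdi\`ere. Their classical dynamics has to account for interference between branches that split and later recombine, and this makes the hypothesis hard to verify. We know of no earlier proof of quantum ergodicity for an elastic polyhedron, or of \eqref{eq:weaver} as a limit in time in any homogeneous body.

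\subsection{Sketch of the results}
Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a polyhedron with independent faces, $A$ a diagonal observable, and $\|f\|_{L^2}=1$.
\begin{enumerate}
\item[(i)] For each $t>0$ and almost every $o\in\Omega$, the limit
$$\cW_A(t,o)=\lim_{h\to0}\langle Aw_{o,h}(t),w_{o,h}(t)\rangle$$
exists, and
$$\lim_{t\to\infty}\int_\Omega|\cW_A(t,o)-\langle a\rangle|^2\,do=0 .$$
\item[(ii)] If $h\to0$ and $T\to\infty$, with no relation between the two, then
$$\int_\Omega\Big|\frac1T\int_0^T\langle Aw_{o,h}(t),w_{o,h}(t)\rangle\,dt-\langle a\rangle\Big|^2do\longrightarrow0 .$$
\end{enumerate}
\end{theorem}

In (i) the waves diffracted by the edges carry no energy in the limit. Part (ii) includes times so long that they can no longer be neglected. The same is true of the next result, in which $\mathsf N(\omega)=\#\{j:\omega_j\le\omega\}$.

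\begin{theorem}\label{thm:qe}
Let $\Omega$ have independent faces. For every orthonormal basis of normal modes and every observable $A$,
\begin{equation}\label{eq:qe}
\lim_{\omega\to\infty}\frac1{\mathsf N(\omega)}\sum_{\omega_j\le\omega}|\langle A\phi_j,\phi_j\rangle-\langle a\rangle|^2=0 .
\end{equation}
If $A,A'$ are diagonal observables with symbols $a,a'$, then moreover
\begin{equation}\label{eq:qm}
\lim_{t\to\infty}\ \lim_{\omega\to\infty}\frac1{\mathsf N(\omega)}\sum_{\omega_j\le\omega}\langle U(-t)AU(t)A'\phi_j,\phi_j\rangle=\langle a\rangle\langle a'\rangle .
\end{equation}
\end{theorem}

Property \eqref{eq:qm} is quantum mixing in the sense of Zelditch \cite{Zel}. Both theorems come from a statement about rays, Theorem \ref{thm:relax}: the semigroup that transports energy along split rays converges to equilibrium \emph{in the $L^2$ norm}, for all initial data. Nothing of this kind can happen with a single wave speed, where the transport is unitary.

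\begin{rem}
Some hypothesis on the faces is needed. In a rectangular box the square of each component of the slowness vector is conserved modulo $c_s^{-2}-c_p^{-2}$ along all rays (compare \cite{BLSS}), so Theorem \ref{thm:relax} fails. We do not claim that independence is necessary. Our proof gives no rate of convergence and no statement for a prescribed pole.
\end{rem}

\subsection{Plan for the proof}
Section \ref{sec:rays} defines the transport semigroup. It describes the waves only if different branches of a ray do not interfere, and in Section \ref{sec:recomb} we prove that they almost never meet again. The proof continues Snell's law to complex directions, where a recombining pair becomes a closed walk in a tree, and enlarges this walk by monodromy until a contradiction results.

Sections \ref{sec:billiard} and \ref{sec:relax} prove convergence to equilibrium. The semigroup dissipates the $L^2$ norm, and this forces a solution to be transported asymptotically by two ordinary billiard maps at once, one for each speed. Any oscillations that persist then define a measure on the cosphere bundle of the boundary phase space which is invariant under both maps. Each billiard forces this measure to be isotropic about its own rays. The two requirements are incompatible because Snell's law is not conformal.

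Section \ref{sec:energy} connects rays with waves, and Section \ref{sec:appl} proves the two theorems.

\section{Rays and their splitting}\label{sec:rays}

In this section we describe the reflection group, the reflection of plane waves at a face, and the resulting transport of energy.

\subsection{The reflection group}
Let $\Gamma\subset O(3)$ be generated by the $R_j$. Part (a) below goes back to \'Swierczkowski \cite{Sw}.

\begin{lemma}\label{lem:group}
\textup{(a)} The regular tetrahedron has independent faces.
\textup{(b)} Independence holds for almost every $(n_1,\dots,n_N)$.
\textup{(c)} If the faces are independent, then $\Gamma$ is dense in $O(3)$.
\end{lemma}

\begin{proof}
(a) Take the normal vectors $y_j=(\pm1,\pm1,\pm1)$ with an even number of minus signs. Then $3R_j\equiv y_jy_j^T \pmod 3$ and $y_i\cdot y_j=-1$ for $i\ne j$. So a reduced word satisfies $3^kR_{j_1}\cdots R_{j_k}\equiv\pm y_{j_1}y_{j_k}^T\not\equiv0$, and is not $I$.

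(b) If a reduced word equals $I$ for a set of normals of positive measure, then
$$\prod_i\big((y_{j_i}\cdot y_{j_i})I-2y_{j_i}y_{j_i}^T\big)=\prod_i(y_{j_i}\cdot y_{j_i})\,I$$
identically in $y_1,\dots,y_N\in\C^3$. Here and below the dot product is bilinear. Take pairwise non-proportional $y_j$ with $y_j\cdot y_j=0$. Then $y_i\cdot y_j\neq0$ for $i\ne j$, so only the right side vanishes.

(c) The group $\Gamma$ contains a nonabelian free group, while a closed subgroup of $O(3)$ not containing $SO(3)$ has an abelian subgroup of finite index.
\end{proof}

\emph{From now on the faces are independent.} The Cayley graph of $\Gamma$ is then a tree, whose edges $e=\{g,gR_j\}$ we call \emph{links}. We write $|g|$ for word length. The link $e$ has the reflection $R_e=gR_jg^{-1}$ and the normal $\pm gn_j$. Left multiplication by $R_e$ exchanges the two sides of $e$, so it preserves no other link. Hence
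\begin{equation}\label{eq:links}
\text{distinct links have non-parallel normals.}
\end{equation}

\subsection{Reflection at a face}
Let $\cB$ be the set of $b=(x,\eta)$ such that $x$ lies on a face, $\eta$ is tangent to that face, $0<|\eta|<1/c_s$ and $|\eta|\neq1/c_p$. It carries the finite measure $db=dx\,d\eta$. Put $\cB_s=\cB$ and $\cB_p=\{b\in\cB:|\eta|<1/c_p\}$. With $n$ the inward unit normal and $\sigma\in\{p,s\}$, set
$$q_\sigma=(c_\sigma^{-2}-|\eta|^2)^{1/2},\qquad \xi_\sigma^\pm=\eta\pm q_\sigma n,$$
taking $q_p$ positive imaginary outside $\cB_p$. For $b\in\cB_\sigma$ these are the outgoing ($+$) and incoming ($-$) slowness vectors. Their polarization spaces are $E^\pm_\sigma(b)=\operatorname{Ran}\pi_\sigma(\xi^\pm_\sigma)\subset\C^3$. Let $E^\pm(b)$ be the abstract orthogonal sum of these spaces over the $\sigma$ with $b\in\cB_\sigma$.

For $e^\pm\in E^\pm(b)$ and $\tau>0$ consider the sum of the plane waves
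\begin{equation}\label{eq:plane}
(c_\sigma^2q_\sigma)^{-1/2}\,e_\sigma^\pm\exp\big(i\tau(\xi^\pm_\sigma\cdot(y-x)-t)\big).
\end{equation}
If $b\notin\cB_p$, add a multiple of the evanescent $p$-wave with slowness $\xi_p^+$. The boundary condition determines this multiple and $e^+=S(b)e^-$ uniquely, and $S(b)$ is unitary and smooth in $b$.

We recall the classical form of $S$; see \cite[Chapter 5]{Ach}. Choose real unit vectors $P\in E_p^\pm$ and $V,H\in E_s^\pm$ with $H$ parallel to $n\times\eta$ and $V\perp H$. The $H$ component reflects by itself with coefficient $\pm1$. The system for the other two components has determinant proportional to $\alpha+\beta\ne0$, where
$$(\alpha,\beta)=(|\eta|^2,\ q_pq_s)\ \text{ if clamped},\qquad(\alpha,\beta)=\big((q_s^2-|\eta|^2)^2,\ 4|\eta|^2q_pq_s\big)\ \text{ if traction-free}.$$
Solving it gives
\begin{equation}\label{eq:coeff}
S_{VV}=\pm\frac{\alpha-\beta}{\alpha+\beta}\ \text{ on }\cB,\qquad
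|S_{PP}|=|S_{VV}|,\quad |S_{PV}|=|S_{VP}|=\frac{2\sqrt{\alpha\beta}}{\alpha+\beta}\ \text{ on }\cB_p .
\end{equation}
These coefficients vanish for only finitely many $|\eta|$. We write $J^\pm(b)$ for the involution of $E_s^\pm(b)$ that is $1$ on $H$ and $-1$ on $V$.

\subsection{The transport semigroup}
The phase space is
$$Z=\Omega\times\Sph\times\{p,s\},\qquad dm=c_\sigma^{-3}\,dx\,dv .$$
The point $z=(x,v,\sigma)$ has velocity $c_\sigma v$, slowness $v/c_\sigma$ and polarization space $E_z=\operatorname{Ran}\pi_\sigma(v)$. For $b$ in an open subset of full measure in $\cB_\sigma$, the $\sigma$-ray leaving $b$ next meets the boundary at a point $T_\sigma b\in\cB_\sigma$, after a time $\ell_\sigma(b)$. Write $(b,r,\sigma)$ for its state at time $r\in(0,\ell_\sigma(b))$. In these coordinates $dm=db\,dr$. The maps $T_p$ and $T_s$ are rescaled copies of the ordinary billiard map, and they preserve $db$.

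A \emph{branch} from $z$ moves freely until it arrives at some $b\in\cB$, continues along any one of the outgoing rays at $b$, and so on. Its \emph{type} is the sequence of modes, faces and inward normals that it encounters. There are countably many finite types, so for almost every $z$ no branch ever meets the boundary outside $\cB$. We consider only such $z$.

\begin{lemma}
There are finitely many branches of any given duration from $z$.
\end{lemma}

\begin{proof}
Otherwise, by K\"onig's lemma, some branch $(x(t),\xi(t))$, with $\xi$ the slowness, has reflections accumulating at a time $t_*$ and a point $x_*$. After some time $t_0$ all of them occur on planes through $x_*$. Then $(x-x_*)\cdot\xi$ is continuous across reflections and has derivative $1$, so it equals $t-t_*$. Let $c$ be the largest speed used after $t_0$, and let $t>t_0$ be a time at which it is used. Then $t_*-t\le|x(t)-x_*|/c\le t_*-t$. So the rest of the branch is straight, a contradiction.
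\end{proof}

For a branch $\gamma$ from $z$ ending at $z_\gamma$, let $S_\gamma:E_z\to E_{z_\gamma}$ be the product of the blocks of $S$ along $\gamma$. For a bounded section $a$ of $\operatorname{End}E$ over $Z$, define
\begin{equation}\label{eq:Pt}
(P_ta)(z)=\sum_{\gamma\text{ of duration }t}S_\gamma^*\,a(z_\gamma)\,S_\gamma .
\end{equation}
This is a semigroup. Since $\sum S_\gamma^*S_\gamma=\Id$, it fixes $\Id$ and does not increase the essential supremum of the operator norm.

Let $a^\pm(t,b)=\bigoplus_\sigma a^\pm_\sigma(t,b)$ be given by \eqref{eq:Pt} for the rays that have just left $b$ ($+$) or are about to arrive at $b$ ($-$). By definition,
\begin{equation}\label{eq:transport}
(P_ta)(b,r,\sigma)=a^+_\sigma(t+r,b),\qquad a^-_\sigma(t,T_\sigma b)=a^+_\sigma(t+\ell_\sigma(b),b),
\end{equation}
and $a^-$ is the block diagonal part of $S^*a^+S$.

Let $\cH=L^2(Z;\operatorname{End}E)$, with the Hilbert--Schmidt norm on the fibers. By \eqref{eq:transport},
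\begin{equation}\label{eq:norm}
\|P_ta\|^2=\sum_\sigma\int_{\cB_\sigma}\int_t^{t+\ell_\sigma(b)}|a^+_\sigma(r,b)|^2\,dr\,db,
\end{equation}
and therefore
\begin{equation}\label{eq:diss}
\|a\|^2-\|P_Ta\|^2=\int_0^T\!\!\int_\cB\big(|a^+|^2-|a^-|^2\big)\,db\,dt=\int_0^T\!\!\int_\cB|S^*a^+S-a^-|^2\,db\,dt .
\end{equation}
Thus $P_t$ extends to a contraction semigroup on $\cH$, which is strongly continuous by \eqref{eq:transport}. We write $\langle a\rangle\Id$ for the orthogonal projection of $a$ onto $\C\Id$. The symbol of a diagonal observable is a section of $\operatorname{End}E$, and for it this notation agrees with \eqref{eq:mean}.

\section{Split rays do not recombine}\label{sec:recomb}

In this section we draw two algebraic consequences from the independence of the faces.

\subsection{Closed chains}
Fix $k\ge2$, indices $j_1,\dots,j_k$ with $j_l\ne j_{l+1}$, and modes $\sigma_0,\dots,\sigma_k$. A \emph{chain} is a sequence $\xi_0,\dots,\xi_k\in\C^3$ with $\xi_l\cdot\xi_l=c_{\sigma_l}^{-2}$ such that
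$$\xi_l=R_{j_l}\xi_{l-1}\ \text{ if }\sigma_l=\sigma_{l-1},\qquad \xi_l-\xi_{l-1}\in\C n_{j_l}\ \text{ otherwise}.$$
It is \emph{closed} if $\xi_k=\xi_0$.

\begin{lemma}\label{lem:chain}
The real vectors $\xi_0$ that begin a closed chain form a null subset of the sphere $|\xi_0|=1/c_{\sigma_0}$.
\end{lemma}

\begin{proof}
Put $D=c_s^{-2}-c_p^{-2}$. Step $l$ replaces the normal component $y=\xi_{l-1}\cdot n_{j_l}$ by $y'=\xi_l\cdot n_{j_l}$, where
$$y'^2=y^2+d_lD,\qquad d_l\in\{0,1,-1\},$$
and $y'=-y$ if $d_l=0$. These equations are monic, so the map from chains to $\xi_0$ is finite. The $\xi_0$ that begin closed chains therefore form an algebraic subset of the irreducible quadric $\xi_0\cdot\xi_0=c_{\sigma_0}^{-2}$. If this subset is proper we are done. Suppose it is the whole quadric.

\smallskip
\emph{Step 1: Chains as walks in the tree.} For a large parameter $\rho$, restrict $\xi_0$ to the curve
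$$\xi_0(s)=\rho\,\zeta(s)+\frac{(0,1,-i)}{2\rho c_{\sigma_0}^2},\qquad \zeta(s)=\Big(s,\frac{1-s^2}2,\,i\,\frac{1+s^2}2\Big),\qquad s\in\C .$$
It lies on the quadric, because $\zeta\cdot\zeta=0$ and $\zeta\cdot(0,1,-i)=1$. For a real unit vector $m$, the polynomial $\zeta(s)\cdot m$ has discriminant $1$. So it has one or two roots, and its derivative is $\pm1$ at each. Non-parallel $m,m'$ give no common root, since the real vector $m\times m'$ is not isotropic.

Let $m$ range over the vectors $gn_j$ with $|g|\le k$, and remove from $\C$ the closed discs of radius $\Lambda/\rho$ about the roots. We choose first $\Lambda$ and then $\rho$ sufficiently large; only finitely many conditions will be imposed on them. The discs are disjoint, so the remaining open set $O$ is connected, and $|\xi_0(s)\cdot m|\geq\Lambda/2$ on $O$.

We claim that over $O$ the chains are exactly those given by
$$y'=\epsilon_l\,y\,(1+d_lD/y^2)^{1/2},$$
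with the principal square root and with signs $\epsilon_l=\pm1$ such that $\epsilon_l=-1$ when $d_l=0$. Given the signs, put $g_0=I$, and $g_l=g_{l-1}R_{j_l}$ or $g_l=g_{l-1}$ according as $\epsilon_l=-1$ or $\epsilon_l=1$. With $m_l=g_{l-1}n_{j_l}$ we have
\begin{equation}\label{eq:unfold}
y=(g_{l-1}\xi_{l-1})\cdot m_l,\qquad g_l\xi_l=g_{l-1}\xi_{l-1}+(\epsilon_ly'-y)\,m_l .
\end{equation}
By induction $g_l\xi_l=\xi_0+O(1/\Lambda)$ and $|y|\geq\Lambda/3$ at each step. This proves the claim, and shows that each sign vector $\epsilon$ gives a chain holomorphic on $O$.

Call $\epsilon$ \emph{closing} if this chain is closed for all $s\in O$. By our assumption and the identity theorem, closing sign vectors exist. Choose one for which
\begin{equation}\label{eq:max}
|g_0|+|g_1|+\dots+|g_k|\quad\text{is maximal.}
\end{equation}
The polynomial $(g_k-I)\xi_0(s)$ is bounded on $O$, so $g_k$ fixes $(1,0,0)$ and $(0,-1,i)$. As $g_k$ is real, $g_k=I$.

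Attach step $l$ to the link $e_l=\{g_{l-1},g_{l-1}R_{j_l}\}$, whose normal is $m_l$. The walk $(g_l)$ crosses this link if $\epsilon_l=-1$, and stays in place otherwise. Pick $l\in\{1,\dots,k-1\}$ with $|g_l|$ largest. The links $e_l$ and $e_{l+1}$ both contain $g_l$, and they differ because $j_l\ne j_{l+1}$. So one of them, say $e$, leads to a longer word and is never crossed. It follows that the whole walk lies on the same side of $e$ as $I$. Every step attached to $e$ has sign $+1$, hence $d_l\neq0$, and all these steps have the same vector $m_l=m$. Define the \emph{levels}
$$\kappa_l=\sum_{l'\le l,\ e_{l'}=e}d_{l'} .$$
Then $\kappa_0=0$, and some level $\kappa\neq0$ is attained.

\smallskip
\emph{Step 2: Monodromy.} Near a root of $\zeta(s)\cdot m$, use $y_0=\xi_0(s)\cdot m$ as the coordinate. The point $y_0=2\Lambda$ lies in $O$. Take a loop in $|y_0|\le2\Lambda$ based there which avoids the roots of $y_0^2+\kappa'D$ for all integers $|\kappa'|\le k$, winds once around one root of $y_0^2+\kappa D$, and winds around none of the others.

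Along the loop, $|\xi_0\cdot m_l|\geq c\rho$ whenever $e_l\ne e$, by \eqref{eq:links}. For such steps $\epsilon_ly'-y=O(1/\rho)$. Induction on $l$ in \eqref{eq:unfold} now shows that our chain continues analytically along the loop, with
$$g_l\xi_l=\xi_0+\Big(\sqrt{y_0^2+\kappa_lD}-y_0\Big)m+O(1/\rho).$$
The square roots here are positive at the start of the loop. At its end, exactly those with $\kappa_l=\kappa$ have changed sign.

The continued chain is still closed, so it belongs to a closing sign vector $\epsilon'$. Reading off the ratios $y'/y$, we see that $\epsilon'_l\ne\epsilon_l$ precisely when exactly one of $\kappa_{l-1},\kappa_l$ equals $\kappa$. These steps are attached to $e$. By induction the new walk is
$$g_l'=R_eg_l\ \text{ if }\kappa_l=\kappa,\qquad g'_l=g_l\ \text{ otherwise}.$$
Since $g_l$ and $I$ lie on the same side of $e$, we have $|R_eg_l|>|g_l|$. This contradicts \eqref{eq:max}.
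\end{proof}

\begin{prop}\label{prop:norecomb}
For almost every $z$, distinct branches from $z$ of equal duration have distinct endpoints in $Z$.
\end{prop}

\begin{proof}
Suppose two branches part at $b\in\cB$ and are later in the same state. They first rejoin at a reflection $b'\in\cB$, at which they arrive in different modes. List the slownesses of the segments of the first branch from $b$ to $b'$, then those of the second from $b'$ back to $b$, and finally the first slowness again. The two ends of a segment lie on different planes, so this list is a closed chain. Its first term is the image of the slowness of $z$ under one of countably many local diffeomorphisms. Now apply Lemma \ref{lem:chain} to each of the countably many choices of indices and modes.
\end{proof}

\subsection{Shear polarization between conversions}
For almost every $b\in\cB_p$, let $b'=T_s^kb$ be the first return to $\cB_p$ under $T_s$. Let
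$$W(b)=S(T_s^{k-1}b)\cdots S(T_sb):E^+_s(b)\to E_s^-(b')$$
be the unitary map produced by the total reflections in between.

\begin{lemma}\label{lem:polar}
For almost every $b\in\cB_p$, the involutions $J^+(b)$ and $W^{-1}J^-(b')W$ are linearly independent.
\end{lemma}

\begin{proof}
Otherwise they agree up to a fixed sign on a set of positive measure on which the type of the ray is constant. Unfold the ray to a straight line of direction $v$. The normals of the faces that it meets become $m_0,\dots,m_k$, which are pairwise non-parallel by \eqref{eq:links}. The involution belonging to $m_l$ is
$$J_l(v)=\frac{2(v\times m_l)(v\times m_l)^T}{1-(v\cdot m_l)^2}-(I-vv^T).$$
By \eqref{eq:coeff}, the $l$th factor of $W$ acts on the two eigenlines of $J_l$ in $v^\perp$ by $\pm1$ and by a nonzero algebraic function of $v\cdot m_l$. The identity $J_0=\pm W^{-1}J_kW$ therefore continues analytically to the complement of a proper algebraic subset of the complex quadric $v\cdot v=1$.

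This quadric contains the line $v=m_0+s\zeta$, where $\zeta\neq0$ and $\zeta\cdot\zeta=\zeta\cdot m_0=0$. For $l\geq1$ the function $v\cdot m_l$ is not constant on the line. So all determinations of $W^{\pm1}$ and $J_k$ are bounded near a generic point of it. But there $v\cdot m_0=1$ and $v\times m_0\ne0$, so $J_0$ is unbounded, a contradiction.
\end{proof}

\section{Invariant tensors of the billiard flow}\label{sec:billiard}

In this section there is only one speed and no splitting. We need a three-dimensional, tensor-valued counterpart of the theorems on triangles in \cite{O1,O2}, from which we take the idea of extracting transverse regularity from a measurable eigenfunction. The proof uses a weighted form of the energy identities of Guillemin--Kazhdan and Pestov; see \cite{GK,PSU}.

\begin{prop}\label{prop:billiard}
Let $\omega\in\R$ and let $f:\Omega\times\Sph\to(\C^3)^{\otimes r}$ be bounded and measurable. Suppose that along almost every billiard trajectory, $f(x+sv,v)=e^{i\omega s}f(x,v)$ between reflections and $f(x,R_jv)=R_j^{\otimes r}f(x,v)$ at reflections on $\Pi_j$.
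\begin{enumerate}
\item[(i)] If $\omega=0$, then $f$ agrees almost everywhere with a continuous $O(3)$-equivariant function of $v$ alone. In particular $T_p$ and $T_s$ are ergodic.
\item[(ii)] If $\omega\ne0$ and $r=0$, then $f=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be the flat manifold obtained by gluing two copies of $\overline\Omega\setminus\cE$ along the faces. Then $f$ defines a tensor-valued function on the unit sphere bundle $SM$ with $Xf=i\omega f$, where $X=v\cdot\nabla$ and $\nabla$ is the $x$-gradient in flat charts. Norms are taken in $L^2(SM)$.

\smallskip
\emph{Step 1: An energy identity.} Expand $u=\sum u_k$ in spherical harmonics in $v$. Then $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$ and $X_+^*=-X_-$. Put $\mathcal C=(v\times\nabla_v)\cdot\nabla$. For $u$ smooth and compactly supported in $x$,
\begin{equation}\label{eq:GK}
\begin{aligned}
(2k+1)(2k+3)\|X_+u_k\|^2&=(k+1)^2\|\nabla u_k\|^2-\|\mathcal Cu_k\|^2,\\
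(2k+1)(2k-1)\|X_-u_k\|^2&=k^2\|\nabla u_k\|^2-\|\mathcal Cu_k\|^2 .
\end{aligned}
\end{equation}
Indeed, these follow from identities between differential operators with constant coefficients in $x$. By rotation and scaling it suffices to test those on $e^{ix_3}Y_k^j(v)$. There $\mathcal C^*\mathcal C=j^2$, and they reduce to the recurrence $v_3Y^j_k=A_{k+1}Y^j_{k+1}+A_kY^j_{k-1}$ with $A_k^2=(k^2-j^2)/(4k^2-1)$.

Fix $0<\delta\le1/2$. Put $\theta_k=(1+\delta k)^{-1}$, and define the first order operator $Y$ by
$$(Yu)_k=(2k+1)\theta_k\,(X_+u_{k-1}-X_-u_{k+1}).$$
Since $(Xu)_k=X_+u_{k-1}+X_-u_{k+1}$, the identities \eqref{eq:GK} give
\begin{align*}
\operatorname{Re}\langle Xu,Yu\rangle&=\sum_k\Big((2k+3)\theta_{k+1}\|X_+u_k\|^2-(2k-1)\theta_{k-1}\|X_-u_k\|^2\Big)\\
&=\sum_k\theta_{k-1}\theta_{k+1}\Big[\Big(1-\delta\frac{k+1}{2k+1}\Big)\|\nabla u_k\|^2+\frac{2\delta}{2k+1}\|\mathcal Cu_k\|^2\Big]=:\|\cD u\|^2 .
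\end{align*}
Here $\cD u$ is the list of all $\nabla u_k$ and $\mathcal Cu_k$, multiplied by the square roots of these positive coefficients. We also compute
$$Ku:=(Y-Y^*)u=(2-\delta)\sum_k\theta_k(\theta_{k+1}X_+u_k+\theta_{k-1}X_-u_k).$$
At each $x$ we have, in the norm of $L^2(\Sph)$,
$$|Yu|\le C_\delta|\nabla u|,\qquad |Ku|\le C_0|\cD u|,$$
with $C_0$ independent of $\delta$. Polarization yields
\begin{equation}\label{eq:energy}
2\langle\cD u,\cD u'\rangle=\langle(X-i\omega)u,Yu'\rangle+\langle Yu,(X-i\omega)u'\rangle-i\omega\langle Ku,u'\rangle .
\end{equation}
This holds whenever $u,u'$ are smooth functions of $x$, with values in $L^2(\Sph)$, on an open set in which $u'$ has compact support.

\smallskip
\emph{Step 2: Regularization near the edges.} Let $M_\eps$ be the part of $M$ at Euclidean distance more than $\eps$ from $\cE$. For a suitable constant $\Lambda$, every point of $M_{\Lambda\eps}$ is the center of an embedded flat ball of radius $2\eps$. So convolution in $x$ with a radial mollifier $\rho_\eps$ of radius $\eps$ is defined on $M_{\Lambda\eps}$, and it commutes with the operators above. Let $f_\eps=\rho_\eps*f$. The operators $\eps\nabla\rho_\eps*$ are uniformly bounded on $L^2$ and tend to zero on test functions, so
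$$\kappa:=\eps+\eps\|\nabla f_\eps\|_{L^2(SM_{\Lambda\eps})}\longrightarrow0\qquad(\eps\to0).$$

Put $T=\kappa/\eps\geq1$. For $z\in SM$ let $t(z)$ be the infimum of $|t|$ over the times $t$ at which the geodesic through $z$ is outside $M_{(\Lambda+3)\eps}$, and let $\vartheta(z)=\min(1,t(z)/T)$. If $\vartheta(z)<1$, the geodesic is outside $M_{(\Lambda+4)\eps}$ at one of $O(T/\eps)$ times in $\eps\mathbb Z$. The complement of $M_{(\Lambda+4)\eps}$ has volume $O(\eps^2)$ and the flow preserves measure, so $\{\vartheta<1\}$ has measure $O(\kappa)$. Also $|X\vartheta|\le1/T$, and $X\vartheta=0$ almost everywhere on $\{\vartheta=1\}$. Hence $g_\eps=\rho_\eps*(\vartheta f)$ has compact support in $M_{\Lambda\eps}$ and satisfies
$$\|g_\eps-f\|\to0,\qquad\|(X-i\omega)g_\eps\|\le C\eps/\sqrt\kappa,\qquad\|\nabla g_\eps\|\le C\sqrt\kappa/\eps .$$
For the last bound, write $g_\eps=f_\eps-\rho_\eps*((1-\vartheta)f)$.

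First apply \eqref{eq:energy} with $u=u'=g_\eps$. It gives $2\|\cD g_\eps\|^2\le C_\delta'+C_0|\omega|\,\|\cD g_\eps\|\,\|g_\eps\|$, so $\cD g_\eps$ is bounded. Thus $\cD f\in L^2$ and $\cD g_\eps\to\cD f$ weakly. Consequently $\cD f_\eps=\rho_\eps*\cD f$ and $Kf_\eps$, extended by zero, converge strongly to $\cD f$ and $Kf$.

Next apply \eqref{eq:energy} with $u=f_\eps$ and $u'=g_\eps$. The first term on the right vanishes, and the second is $O(\kappa/\eps)\cdot O(\eps/\sqrt\kappa)\to0$. In the limit,
$$2\|\cD f\|^2=-i\omega\langle Kf,f\rangle .$$
So $\|\cD f\|\le C_0|\omega|\|f\|$ for all $\delta$. Letting $\delta\to0$ we find first that $\nabla f\in L^2$. It follows that $Kf\to2Xf$, and hence that
$$\|\nabla f\|^2\le\omega^2\|f\|^2=\|Xf\|^2 .$$
The derivatives of $f$ perpendicular to $v$ therefore vanish. As $\Omega\setminus\cE$ is connected, $f(x,v)=e^{i\omega x\cdot v}g(v)$ on $\Omega\times\Sph$.

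\smallskip
\emph{Step 3: The reflections.} Extend $f$ to $x\in\R^3$ by this formula. The reflection condition says that $f$ is equivariant under the affine reflections in the planes $\Pi_j$. If $\omega=0$, then $g$ is $\Gamma$-equivariant, hence $O(3)$-equivariant as an element of $L^2$ by Lemma \ref{lem:group}(c). Averaging over $O(3)$ gives a continuous representative.

If $\omega\neq0$ and $r=0$, the function $\int f(x,v)\,dv$ tends to zero at infinity and is invariant under the affine reflections. Every orbit of the group that they generate is unbounded. Otherwise the planes would have a common point, and $\Omega$ would be a cone. So this function vanishes, and $g=0$ by uniqueness of the Fourier transform.
\end{proof}

\section{Convergence to equilibrium}\label{sec:relax}

We now use both speeds to prove the main dynamical result.

\begin{theorem}\label{thm:relax}
For every $a\in\cH$, $\ \|P_ta-\langle a\rangle\Id\|\to0$ as $t\to\infty$.
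\end{theorem}

\subsection{Reduction to a scalar function}
For bounded functions on $(0,\infty)\times\cB$, extended by zero to $t<0$, write $G\sim G'$ if
$$\frac1T\int_0^T\!\!\int_\cB|G-G'|^2\,db\,dt\to0\qquad(T\to\infty),$$
and similarly over subsets of $\cB$. By boundedness, it suffices to check this on each of countably many sets covering almost all of $\cB$. Therefore we may cancel an almost everywhere nonzero factor depending only on $b$. We may also shift $t$ by a function of $b$, and compose with $T_\sigma$.

\begin{lemma}\label{lem:scalar}
Let $a$ be bounded and $F=\frac12\tr a^+_s$. Then $a^\pm\sim F\,\Id$, and
\begin{equation}\label{eq:both}
F(t,T_\sigma b)\sim F(t+\ell_\sigma(b),b)\quad\text{on }\cB_\sigma,\qquad\sigma=p,s .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:diss}, $S^*a^+S\sim a^-$. On $\cB_p$, unitarity of $S$ shows that the $PV$, $PH$ and $HP$ entries of $S^*a^+S$ are
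$$\overline{S_{PP}}\,S_{PV}\,(a^+_{PP}-a^+_{VV}),\qquad\pm\overline{S_{VP}}\,a^+_{VH},\qquad\pm S_{VP}\,a^+_{HV}.$$
These entries of $a^-$ are zero. By \eqref{eq:coeff} we get $a^+\sim\operatorname{diag}(a^+_{VV},a^+_{VV},a^+_{HH})$. This matrix commutes with that of $S$, so it also describes $a^-$. With $G=\frac12(a^+_{HH}-a^+_{VV})$ we thus have
$$a_p^\pm\sim F-G,\qquad a_s^\pm\sim F\,\Id+GJ^\pm\qquad\text{on }\cB_p .$$

Outside $\cB_p$ we have $a^-=S^*a^+S$ exactly. Let $b'$ and $W$ be as in Lemma \ref{lem:polar}, and let $\ell$ be the travel time from $b$ to $b'$. By \eqref{eq:transport}, $a_s^+(t+\ell,b)=W^{-1}a_s^-(t,b')W$. Taking trace-free parts,
$$G(t+\ell,b)\,J^+(b)\sim G(t,b')\,W^{-1}J^-(b')W .$$
Lemma \ref{lem:polar} gives $G\sim0$. So the trace-free part of $a_s^\pm$ is $\sim0$ on $\cB_p$. Its norm is unchanged along rays and at total reflections, and almost every $T_s$-orbit enters $\cB_p$ by ergodicity. Hence it is $\sim 0$ on all of $\cB$. This proves $a^\pm\sim F\,\Id$, and \eqref{eq:both} follows from \eqref{eq:transport}.
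\end{proof}

\begin{lemma}\label{lem:weak}
If $a,\varphi\in\cH$ and $\langle a\rangle=0$, then $T^{-1}\int_0^T|\langle P_ta,\varphi\rangle|^2dt\to0$.
\end{lemma}

\begin{proof}
For a strongly continuous contraction semigroup on a Hilbert space, this conclusion holds whenever $a$ is orthogonal to all $a'$ satisfying $P_ta'=e^{i\omega t}a'$ with $\omega$ real. This is the Jacobs--Glicksberg--de Leeuw decomposition; see \cite{Eis}. So we must show that every such $a'$ is a multiple of $\Id$.

The projection onto the eigenspace is the strong limit of $T^{-1}\int_0^Te^{-i\omega t}P_t\,dt$, which preserves boundedness. We may thus assume that $a'$ is bounded. Its boundary values depend on $t$ only through the factor $e^{i\omega t}$, so the relations of Lemma \ref{lem:scalar} are equalities. Hence $a'$ is scalar, and on each of the two components of $Z$ it satisfies the hypothesis of Proposition \ref{prop:billiard}, with $\omega/c_\sigma$ in place of $\omega$. It is therefore constant on each component. The constants agree because their boundary values agree on $\cB_p$.
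\end{proof}

\subsection{Snell's law is not conformal}
The maps $T_\sigma$ lift to the cosphere bundles $S^*\cB_\sigma$.

\begin{lemma}\label{lem:nomeasure}
Let $\nu$ be a positive measure on $S^*\cB$ whose projection to $\cB$ is at most $C\,db$. If the restriction of $\nu$ over $\cB_\sigma$ is invariant under the lift of $T_\sigma$ for both $\sigma=p$ and $\sigma=s$, then $\nu=0$.
\end{lemma}

\begin{proof}
Write $\nu=\int\nu_b\,db$, and fix $\sigma$. Pull back a covector at $b\in\cB_\sigma$ by the map $(b,r,\sigma)\mapsto b$. This gives a covector $\kappa\cdot dx+\zeta\cdot dv$ along the $\sigma$-ray from $b$, with $\kappa,\zeta\perp v$. Over a distance $s$ the pair $(\kappa,\zeta)$ becomes $(\kappa,\zeta-s\kappa)$, and at a specular reflection both vectors are multiplied by $R_j$. So on the invariant set $\{\kappa\ne0\}$, the function $\kappa\cdot\zeta/|\kappa|^2$ strictly decreases under the lift of $T_\sigma$. By Poincar\'e recurrence this set is $\nu$-null. Thus $\nu_b$ is carried by the circle of directions
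$$\{\zeta\cdot dv\}/\R_+=\{\theta\cdot d\eta\}/\R_+ ,$$
and the second description does not involve $\sigma$.

Normalize $|\zeta|=1$. The moments $\int\zeta^{\otimes r}d\nu_b$, extended as constants along rays, satisfy the hypothesis of Proposition \ref{prop:billiard}(i). So they are invariant under rotations about $v$. It follows that $\nu_b$ is a constant multiple of arc length on the circle $|\zeta|=1$, the constant being independent of $b\in\cB_\sigma$.

The norm $|\zeta|$ is dual to the round metric in $v=c_\sigma(\eta+q_\sigma n)$. Splitting $\theta$ into its components parallel and perpendicular to $\eta$, we find
$$c_\sigma^2|\zeta|^2=(1-c_\sigma^2|\eta|^2)\,\theta_\parallel^2+\theta_\perp^2 .$$
For $b\in\cB_p$, the two quadratic forms with $\sigma=p$ and $\sigma=s$ are not proportional. Hence neither are their arc length measures on the circle of directions. So $\nu_b=0$ almost everywhere on $\cB_p$. Since the mass of $\nu_b$ is constant on $\cB_s=\cB$, we get $\nu=0$.
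\end{proof}

\subsection{Proof of Theorem \ref{thm:relax}}
The principle that oscillations cannot persist when the derivative has no invariant measure on directions is familiar for random diffeomorphisms; see \cite{BFP,DD}. We apply it through defect measures, which allows us to ignore the discontinuities caused by the edges.

We may assume that $a$ is bounded and $\langle a\rangle=0$. By density we may also replace $a$ with $\int\chi(r)P_ra\,dr$, where $\chi\in C_c^\infty(0,\infty)$. Then $F$ and $\partial_tF$ are bounded for $t>0$. Put $F_r(t,b)=F(t+r,b)$.

If $\varphi\in L^2$ is supported in $\{t_0<t<t_0+\ell_s(b)\}$, then by \eqref{eq:transport} the pairing $\langle F_r,\varphi\rangle$ is, for large $r$, the inner product of $P_{r+t_0}a$ with a fixed element of $\cH$. Countably many such sets cover almost all of $\R\times\cB$. Lemma \ref{lem:weak} and the boundedness of $F$ therefore give
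\begin{equation}\label{eq:compact}
\frac1T\int_0^T\|KF_r\|^2dr\to0
\end{equation}
for every compact operator $K$ on $L^2(\R\times\cB)$ with compactly supported kernel.

Let $Q$ range over the classical pseudodifferential operators of order $0$ on $\R\times\cB$ with compactly supported kernel, and let $q$ denote the principal symbol. By \eqref{eq:compact} and G\aa rding's inequality, exactly as in \cite{Ger,Tar}, every sequence $T\to\infty$ has a subsequence along which
$$\frac1T\int_0^T\langle QF_r,F_r\rangle\,dr\longrightarrow\int q\,d\tilde\nu\qquad\text{for all }Q,$$
where $\tilde\nu$ is a positive Radon measure on $S^*(\R\times\cB)$.

The measure $\tilde\nu$ is invariant under translation in $t$, and its projection is at most $\|F\|_\infty^2dt\,db$. It is supported where the variable dual to $t$ vanishes. To see this, take $Q=K\partial_t$ with $K$ of order $-1$, and apply \eqref{eq:compact} to $K^*$. So $\tilde\nu=dt\otimes\nu$ for a measure $\nu$ on $S^*\cB$ whose projection is at most $C\,db$.

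The map $\Psi_\sigma(t,b)=(t-\ell_\sigma(b),T_\sigma b)$ is a measure preserving diffeomorphism between open subsets of full measure in $\R\times\cB_\sigma$, and $F\circ\Psi_\sigma\sim F$ by \eqref{eq:both}. Conjugating $Q$ by $\Psi_\sigma$ shows that $\tilde\nu$ is invariant under the lift of $\Psi_\sigma$ over these open sets. Their complements in $\R\times\cB_\sigma$ carry no mass, by the bound on the projection. On covectors with no $dt$ component, the lift of $\Psi_\sigma$ acts as the lift of $T_\sigma$. Lemma \ref{lem:nomeasure} now gives $\nu=0$.

Taking for $Q$ multiplication operators, we conclude that $F\sim0$, and so $a^+\sim0$. By \eqref{eq:norm}, $T^{-1}\int_0^T\|P_ta\|^2dt\to0$. Since $\|P_ta\|$ is nonincreasing, it tends to zero. \qed

\section{Propagation of energy}\label{sec:energy}

In this section we show that $P_t$ describes the high-frequency energy of the fundamental solution. For $\psi\in L^2(\R^3;\C^3)$ let
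$$e_{o,\psi}(y)=(2\pi h)^{-3/2}\int e^{i(y-o)\cdot\xi/h}\psi(\xi)\,d\xi,\qquad y\in\Omega .$$
Then $\|e_{o,\psi}\|\le\|\psi\|$, with equality in the limit $h\to0$, and $f_{o,h}=e_{o,\hat f}$. Let $\Theta_h$ be the spectral projection of $h^2L$ onto $[0,1]$, and put $\chi_0(\xi)=\sum_\sigma\mathbf 1_{c_\sigma|\xi|\le1}\pi_\sigma(\xi)$.

\begin{prop}\label{prop:egorov}
Fix $t>0$. For almost every $o$, all $\psi,\psi'\in L^2$ and all diagonal observables $A$,
\begin{equation}\label{eq:egorov}
\lim_{h\to0}\langle AU(t)e_{o,\psi},U(t)e_{o,\psi'}\rangle=\sum_\sigma\int\big\langle (P_ta)(o,\xi/|\xi|,\sigma)\,\pi_\sigma\psi(\xi),\pi_\sigma\psi'(\xi)\big\rangle\,d\xi .
\end{equation}
Moreover, $\|\Theta_he_{o,\psi}-e_{o,\chi_0\psi}\|\to0$.
\end{prop}

\subsection{Phases}
Consider a branch $\gamma$ of fixed type from $(o,\xi/|\xi|,\sigma)$, and put $\tau=c_\sigma|\xi|$. Let $\xi=\xi_0,\xi_1,\dots,\xi_k=\xi_\gamma$ be $\tau$ times its successive slownesses. Each step preserves the tangential component $\xi_{\rm tan}$ and $\tau$, and $d\xi=(c_\sigma^2q_\sigma)^{-1}d\xi_{\rm tan}\,d\tau$. Hence $\xi\mapsto\xi_\gamma$ is a diffeomorphism between open cones, homogeneous of degree one. Its Jacobian $\mathcal J_\gamma$ is the product, over the reflections, of the ratio of the incoming to the outgoing value of $c_\sigma^2q_\sigma$.

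Choose a point $y_l$ on the plane of the $l$th reflection, and set
$$\Phi_\gamma(r,y,\xi)=\xi_\gamma\cdot y-\xi\cdot o-r\tau+\sum_{l=1}^k(\xi_{l-1}-\xi_l)\cdot y_l .$$
The phases before and after a reflection agree on the reflecting plane. The equation $\nabla_\xi\Phi_\gamma=0$ has a unique solution $y=x_\gamma(r,\xi)$, given by
\begin{equation}\label{eq:affine}
(\partial\xi_\gamma/\partial\xi)^Tx_\gamma=o+\text{a function of }(r,\xi).
\end{equation}
This point moves with the velocity of the last segment of $\gamma$, and by induction it passes through the last reflection point at the correct time. So it traces that segment, prolonged to a straight line.

\begin{lemma}\label{lem:pole}
Fix $t>0$. Almost every $z=(o,v,\sigma)$ has the following property. If branches $\gamma$ from $z$ and $\gamma'$ from $z'=(o,v',\sigma')$, both of duration $t$, have the same endpoint in $Z$, then $z=z'$ and $\gamma=\gamma'$.
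\end{lemma}

\begin{proof}
Fix the two types, and define $\xi'(\xi)$ by $\xi_{\gamma'}(\xi')=\xi_\gamma(\xi)$. By \eqref{eq:affine}, equality of the endpoints implies
$$o=(\partial\xi'/\partial\xi)^{-T}o+\text{a function of }\xi .$$
For fixed $\xi$ this holds on a null set of $o$, unless $\partial\xi'/\partial\xi=I$. In that case $\xi'=\xi$ by Euler's identity. Both branches have the same $\tau$, so also $\sigma'=\sigma$. Thus $z'=z$, and Proposition \ref{prop:norecomb} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:egorov}}
Call $(v,\sigma)$ \emph{good} if all branches from $(o,v,\sigma)$ are defined up to time $t$ and none reflects at time $t$. This is an open condition. For almost every $o$, almost every $(v,\sigma)$ is good and satisfies Lemma \ref{lem:pole}. Fix such an $o$. By density and linearity we may assume that $\psi=\pi_\sigma\psi\in C_c^\infty(\R^3\setminus0)$ is supported in an arbitrarily narrow cone about a good direction, and likewise for $\psi'$.

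\smallskip
\emph{Step 1: An approximate solution.} For each segment of the finite tree of branches, labeled by the branch $\gamma$ leading to it, let
$$u_\gamma(r,y)=(2\pi h)^{-3/2}\int e^{i\Phi_\gamma(r,y,\xi)/h}\,\mathcal J_\gamma^{1/2}\,S_\gamma\psi(\xi)\,d\xi .$$
This is an exact solution of the elastic equation on $\R\times\R^3$. At each total reflection, add the corresponding superposition of evanescent waves. The factor $\mathcal J_\gamma^{1/2}$ matches the normalization in \eqref{eq:plane}. So the waves that meet at one reflection together satisfy the boundary condition exactly, on the whole plane.

By nonstationary phase, $u_\gamma$ and its derivatives are locally $O(h^\infty)$ away from the lines $y=x_\gamma(r,\xi)$, $\xi\in\operatorname{supp}\psi$. An evanescent wave, on the inner side of its plane, is $O(h^\infty)$ away from the corresponding reflection points in space-time.

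Multiply $u_\gamma$ by a space-time cutoff that equals $1$ near the closed segment of the central ray and is supported in a thin neighborhood of it. Cut off each evanescent wave near its reflection point in the same way. All reflections are transversal and occur inside faces. So if the cone is narrow enough, the prolonged rays meet the set where a cutoff varies only outside $[0,t]\times\overline\Omega$. The sum of the truncated waves then satisfies the equation and the boundary conditions up to $O(h^\infty)$ in $C^\infty$, and it vanishes near $\cE\cap\partial\Omega$. After an $O(h^\infty)$ correction we obtain $u[\psi]$, smooth on $[0,t]$ with values in the domain of $L$, such that
\begin{equation}\label{eq:approx}
u[\psi](0)=e_{o,\psi},\quad(\partial_r^2+L)u[\psi]=0,\quad ih\partial_ru[\psi]=u[\tau\psi],\quad h^2Lu[\psi]=u[\tau^2\psi],
\end{equation}
all up to $O(h^\infty)$ in $L^2$.

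\smallskip
\emph{Step 2: The half-wave group.} At $r=0$ and $r=t$ no evanescent waves are present, so $\|u[\psi]\|\le C\|\psi\|+O(h^\infty)$ by Plancherel's theorem. At these two times,
\begin{equation}\label{eq:fc}
\chi(h^2L)u[\psi]=u[\chi(\tau^2)\psi]+o(1)
\end{equation}
for every $\chi\in C_0([0,\infty))$ that is smooth on $(0,\infty)$. Indeed, \eqref{eq:approx} gives this for the powers of $(1+x)^{-1}$, and their span is uniformly dense.

Taking $r=0$ gives the assertion about $\Theta_h$. By density we may assume $\tau\neq1$ on $\operatorname{supp}\psi$. We then choose $\chi$ vanishing near $1$ with $\chi(\tau^2)\psi=\psi$, and apply \eqref{eq:fc} to $\chi$ and to $\mathbf 1_{[0,1]}\chi$.

Taking $\chi(x)=\sqrt x/(1+x)$ and the amplitude $(1+\tau^2)\psi$ gives $h\sqrt Lu[\psi]=u[\tau\psi]+o(1)$. Therefore $w=h(i\partial_r+\sqrt L)u[\psi/2\tau]$ equals $u[\psi]+o(1)$ at $r=0$ and at $r=t$. It also satisfies $(i\partial_r-\sqrt L)w=O(h^\infty)$. Duhamel's formula yields
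$$U(t)e_{o,\psi}=\sum_{\gamma\text{ of duration }t}u_\gamma(t)+o(1)\qquad\text{in }L^2(\Omega).$$

\smallskip
\emph{Step 3: Absence of interference.} In the variable $\theta=\xi_\gamma$ we have
$$u_\gamma(t,y)=(2\pi h)^{-3/2}\int e^{i(y\cdot\theta-G_\gamma(\theta))/h}\psi_\gamma(\theta)\,d\theta,\qquad\psi_\gamma=\mathcal J_\gamma^{-1/2}S_\gamma\psi,$$
where $G_\gamma$ is homogeneous of degree one and $\nabla G_\gamma=x_\gamma(t,\xi)\in\Omega$. Up to $O(h)$, the operator $A$ multiplies the amplitude by $a(\nabla G_\gamma,\theta)$. For a branch $\gamma'$ belonging to $\psi'$, Plancherel's theorem then gives
$$\langle Au_\gamma(t),u'_{\gamma'}(t)\rangle=\int e^{i(G_{\gamma'}-G_\gamma)/h}\big\langle a(\nabla G_\gamma,\theta)\psi_\gamma,\psi'_{\gamma'}\big\rangle\,d\theta+O(h).$$

If the final modes differ, the integrand vanishes because $a$ is diagonal. Suppose they agree. The open set where $\nabla G_\gamma\ne\nabla G_{\gamma'}$ contributes $o(1)$, by the Riemann--Lebesgue lemma. On its complement $G_\gamma=G_{\gamma'}$ by homogeneity, and the two branches have the same endpoint. By Lemma \ref{lem:pole} they are then, for almost every $\theta$, the same branch with the same initial covector and mode. Changing variables back to $\xi$ and summing over $\gamma$, we obtain \eqref{eq:egorov} from \eqref{eq:Pt}. \qed

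\section{Application to the fundamental solution and the normal modes}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The limit exists by Proposition \ref{prop:egorov}. With $k(v)=\int_0^\infty|\hat f(rv)|^2r^2dr\in L^1(\Sph)$, formula \eqref{eq:egorov} gives
$$|\cW_A(t,o)-\langle a\rangle|\le\sum_\sigma\int_{\Sph}\big|P_ta-\langle a\rangle\Id\big|(o,v,\sigma)\,k(v)\,dv .$$
The section $P_ta-\langle a\rangle\Id$ is bounded uniformly in $t$, and tends to zero in $L^2$ by Theorem \ref{thm:relax}. So the right side tends to zero in $L^2(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qe}]
Put $h=1/\omega$ and $\mathsf N=\mathsf N(\omega)=\|\Theta_h\|^2_\HS$. For a bounded, compactly supported matrix function $\chi$ with columns $\chi_i$, let $Q_\chi=\mathbf 1_\Omega\,\chi(hD)\,\mathbf 1_\Omega$. The columns of its kernel are $(2\pi h)^{-3/2}e_{o,\chi_i}$. So for every bounded operator $B$,
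\begin{equation}\label{eq:HS}
(2\pi h)^3\langle BQ_\chi,Q_\chi\rangle_\HS=\sum_i\int_\Omega\langle Be_{o,\chi_i},e_{o,\chi_i}\rangle\,do .
\end{equation}

We first compare $\Theta_h$ with $Q_{\chi_0}$. Let $\chi=\mathbf 1_{|\xi|\le R}I$ with $R>1/c_s$. The last assertion of Proposition \ref{prop:egorov} and dominated convergence give $\|\Theta_hQ_\chi-Q_{\chi_0}\|_\HS=o(h^{-3/2})$. On the range of $\Theta_h$, Korn's inequality gives $\|u\|_{H^1}\le Ch^{-1}\|u\|$. Extension by zero is bounded on $H^{1/4}$ for a Lipschitz domain, so $\|(I-Q_\chi)\Theta_h\|\le CR^{-1/4}$. Hence
$$\|\Theta_h-Q_{\chi_0}\|_\HS\le CR^{-1/4}\mathsf N^{1/2}+o(h^{-3/2}).$$
For large $R$ this shows that $\mathsf N=O(h^{-3})$. Letting $R\to\infty$, we get $\|\Theta_h-Q_{\chi_0}\|_\HS=o(h^{-3/2})$. In particular $(2\pi h)^3\mathsf N\to\frac13\|\Id\|_\cH^2$.

Write $A(t)=U(-t)AU(t)$. We may now replace $\Theta_h$ by $Q_{\chi_0}$ in $\langle A(t)A'\Theta_h,\Theta_h\rangle_\HS$. Since $A'e_{o,\psi}=e_{o,a'(o,\cdot)\psi}+o(1)$, formulas \eqref{eq:HS} and \eqref{eq:egorov} give, for each $t>0$,
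\begin{equation}\label{eq:corr}
\lim_{h\to0}\frac1{\mathsf N}\langle A(t)A'\Theta_h,\Theta_h\rangle_\HS=\frac1{\|\Id\|_\cH^2}\int_Z\tr\big[(P_ta)\,a'\big]\,dm .
\end{equation}
Theorem \ref{thm:relax} now yields \eqref{eq:qm}.

Formula \eqref{eq:corr} remains true when constants are added to $A$ and $A'$. Let $A$ be diagonal, $B=A-\langle a\rangle$, and $B_T=T^{-1}\int_0^TB(t)\,dt$. As $\Theta_h$ commutes with $U(t)$,
$$\|B_T\Theta_h\|_\HS^2=\frac2T\operatorname{Re}\int_0^T\Big(1-\frac tT\Big)\langle B^*(t)B\Theta_h,\Theta_h\rangle_\HS\,dt .$$
By \eqref{eq:corr} and Theorem \ref{thm:relax},
\begin{equation}\label{eq:var}
\lim_{T\to\infty}\ \lim_{h\to0}\ \mathsf N^{-1}\|B_T\Theta_h\|^2_\HS=0 .
\end{equation}
Since $|\langle B\phi_j,\phi_j\rangle|=|\langle B_T\phi_j,\phi_j\rangle|\le\|B_T\phi_j\|$, this proves \eqref{eq:qe} for diagonal $A$.

It remains to treat symbols of the form $a=\pi_pa\pi_s+\pi_sa\pi_p$, for which $\langle a\rangle=0$. Let $A''$ have compactly supported kernel and principal symbol
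$$(c_p^2-c_s^2)^{-1}|\xi|^{-2}(\pi_pa\pi_s-\pi_sa\pi_p).$$
Then $A-[L,A'']$ is compact and $\langle[L,A'']\phi_j,\phi_j\rangle=0$. So $\langle A\phi_j,\phi_j\rangle\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
It suffices to show that $\int_\Omega\|B_Te_{o,\psi}\|^2do\to0$ for every $\psi\in L^2$. By density and a rescaling of $h$, we may assume that $\psi$ is bounded and supported in $c_p|\xi|<1$. Then $e_{o,\psi}=\Theta_he_{o,\psi}+o(1)$ for almost every $o$. Apply \eqref{eq:HS} to the matrix $\chi$ whose only nonzero column is $\psi$. Since $\|Q_\chi\|\le\|\psi\|_\infty$, we get
$$\int_\Omega\|B_Te_{o,\psi}\|^2do\le Ch^3\|B_T\Theta_h\|^2_\HS+o(1)$$
as $h\to0$, uniformly in $T$. Dividing $[0,T]$ into intervals of a fixed length $T_0$ gives
$$\|B_T\Theta_h\|_\HS\le\|B_{T_0}\Theta_h\|_\HS+\|B\|\,\mathsf N^{1/2}\,T_0/T .$$
Let $h\to0$ and $T\to\infty$, and then let $T_0\to\infty$ using \eqref{eq:var}.
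\end{proof}

\end{document}
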